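\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\hh}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Random point potentials on hyperbolic space:\\ extended states and the mobility edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
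Put a point potential at every point of a cocompact lattice in the hyperbolic space of dimension $d=2$ or $3$, with independent Cauchy distributed couplings. We prove that the resulting operator has an Anderson transition, for every lattice and every strength of the disorder. Almost surely its spectrum is the whole real line, pure point at low energies and purely absolutely continuous at high energies. As the scatterers become weak, the two regions meet at the distance $(d-1)^2/4$ below the spectrum of the free Laplacian.

The main tool is a criterion for absolutely continuous spectrum which involves only the averaged Green's function and needs no tree structure. It also shows that the Anderson model with weak Cauchy disorder has absolutely continuous spectrum on every Cayley graph of a non-amenable group with the rapid decay property, in particular of a non-elementary hyperbolic group.
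\end{abstract}

\section{Introduction}

\subsection{Point potentials on hyperbolic space}

Let $d\in\{2,3\}$ and $n:=d-1$. On $L^2(\hh^d)$ we consider the shifted Laplacian
\[
H_0:=-\Delta-\frac{n^2}{4}.
\]
Its spectrum is $[0,\infty[$ and is purely absolutely continuous. We write the spectral parameter as $z=-\beta^2$ with $\Re\beta>0$, and denote the integral kernel of $(H_0-z)^{-1}$ by $G(z;x,y)$.

Derezi\'nski, Ga\ss{} and Ruba \cite{DGR} describe the perturbations of $H_0$ by one point potential. If it is located at $o$ and has the parameter $\gamma\in\rr$, then Green's function is
\begin{equation}\label{one}
G(z;x,y)+\frac{G(z;x,o)G(z;o,y)}{\gamma+\Sigma(z)},\qquad
\Sigma(-\beta^2)=\begin{cases}\frac1{2\pi}\psi(\frac12+\beta),&d=2,\\[2pt] \frac{\beta}{4\pi},&d=3.\end{cases}
\end{equation}
Here $\psi$ is the digamma function and $\Sigma$ is the {\em self-energy}. A large $|\gamma|$ means a weak scatterer.

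One center does not change the continuous spectrum. The basic question about a homogeneous random medium of such scatterers is whether waves still propagate through it. This is the subject of our paper.

\subsection{Random point potentials}

Let $\Gamma$ be a discrete cocompact group of isometries of $\hh^d$, and let $o\in\hh^d$ have trivial stabilizer. We identify $\Gamma$ with the orbit $\Gamma o$. To every $x\in\Gamma$ we attach a number $\gamma_x\in\rr$, and we write $\gamma$ for the corresponding diagonal operator on $\ell^2(\Gamma)$. Set
\begin{equation}\label{defM}
T_{xy}(z):=\begin{cases}G(z;x,y),&x\ne y,\\0,&x=y,\end{cases}\qquad
M(z):=T(z)-\Sigma(z),\qquad g(z):=\big(\gamma-M(z)\big)^{-1}.
\end{equation}
The many-center version of \eqref{one} is
\begin{equation}\label{krein}
G(z;x,y)+\sum_{x',y'\in\Gamma}G(z;x,x')\,g_{x'y'}(z)\,G(z;y',y).
\end{equation}
It is the resolvent kernel of a self-adjoint operator $H^\gamma$, see Subsect.~\ref{ham}.

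We take the $\gamma_x$ independent, with the Cauchy law
\begin{equation}\label{cauchy}
\frac1\pi\,\frac{\lambda\,\dd t}{(t-\gamma_0)^2+\lambda^2},\qquad\gamma_0\in\rr,\quad\lambda>0.
\end{equation}
Equivalently, $\gamma_x=\gamma_0+\lambda\tan\vartheta_x$, where $\vartheta_x$ is uniformly distributed on the circle $\rr/\pi\mathbb Z$ of self-adjoint boundary conditions at $x$. The scatterers become weak as $\lambda\to\infty$.

\begin{theorem}\label{main}
For every $\Gamma$ as above and every $\lambda>0$ there are finite numbers $E_-(\lambda)\le-\frac{n^2}4\le E_+(\lambda)$ such that for every $\gamma_0$ the following holds almost surely.
\begin{enumerate}
\item The spectrum of $H^\gamma$ is $\rr$.
\item In $]E_+(\lambda),\infty[$ the spectrum is purely absolutely continuous.
\item In $]-\infty,E_-(\lambda)[$ the spectrum is pure point.
\end{enumerate}
Moreover,
\[
\lim_{\lambda\to\infty}E_-(\lambda)=\lim_{\lambda\to\infty}E_+(\lambda)=-\frac{(d-1)^2}{4}.
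\]
\end{theorem}

The main assertion is 2. Note that for weak scatterers the extended states reach into $]-\frac{n^2}4,0[$, where $H_0$ has no spectrum. The limiting mobility edge is the bottom of the spectrum of $H_0$ on $L^1$, cf.\ \cite{DST}.

The method is not tied to point potentials. Let $\Gamma$ be a finitely generated group with word length $|\cdot|$, and let $L$ be its left regular representation. One says that $\Gamma$ has the {\em rapid decay property} if there are $C,N$ such that
\begin{equation}\label{RD}
\Big\|\sum_{|y|\le r}a_yL(y)\Big\|\le C(1+r)^N\Big(\sum_{|y|\le r}|a_y|^2\Big)^{1/2}\qquad\text{for all $r$ and $a$}.
\end{equation}
All word hyperbolic groups have this property \cite{Jo,Ha}. In particular this applies to the groups of Theorem~\ref{main}.

\begin{theorem}\label{cayley}
Let $\Gamma$ be a finitely generated non-amenable group with the rapid decay property. Let $A$ be the adjacency operator of a Cayley graph of $\Gamma$ with a finite symmetric generating set. There is $\lambda_0>0$ such that for $0<\lambda<\lambda_0$ the operator $A+\gamma$ on $\ell^2(\Gamma)$ almost surely has nonempty absolutely continuous spectrum.
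\end{theorem}

Here $\gamma$ is an ordinary potential, so weak disorder means small $\lambda$. Examples include the tessellations of $\hh^2$ associated with surface groups and with cocompact reflection groups.

The Cauchy law is used in an essential way, and we do not treat other distributions. We also make no statement about the interval $[E_-(\lambda),E_+(\lambda)]$, nor about the Euclidean space.

\subsection{Comparison with the literature}

Point potentials with many centers are a classical subject \cite{AGHH}. Localization for random couplings in the Euclidean space is proved, for example, in \cite{HKK}. Part 3 of Theorem~\ref{main} is a routine application of the methods of Aizenman and Molchanov \cite{AM,Ai} and of Simon and Wolff \cite{SW}. We include it to show that the threshold $-\frac{n^2}4$ is sharp.

Absolutely continuous spectrum on regular trees was established by Klein \cite{Kl}. Other proofs are given in \cite{ASW,FHS}, and an extension to the product of a tree with a finite graph in \cite{KS}. Aizenman and Warzel \cite{AW1} proved that on trees resonances produce extended states throughout the $\ell^1$ spectrum when the disorder is weak and unbounded, in agreement with the threshold found in \cite{AT}. Aggarwal and Lopatto \cite{AL} obtained a mobility edge on trees of large degree. All these works use the recursion for Green's function which comes from cutting the graph into independent branches. Hyperbolic space and its tessellations have one end and admit no such recursion.

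For general transitive graphs, \cite{AW2} gives conditions under which resonances exclude point spectrum. They include assumptions on the correlations of the random Green's function. For hyperbolic tessellations an Anderson transition has been observed numerically \cite{CMB}. We do not know of an earlier proof of absolutely continuous spectrum for an ergodic disordered operator with independent couplings on $\hh^d$ or on a cocompact tessellation of it.

Several of our ideas are borrowed. From \cite{AW1} we take the overall scheme: the imaginary part of Green's function is tight around its typical value, and a second moment count of resonances contradicts this unless the typical value stays positive. For the tree with Cauchy disorder, our Theorem~\ref{crit} reduces to the Lyapunov exponent criterion of that paper. The exact average over Cauchy variables is due to Lloyd \cite{Ll}, and its use with subharmonicity is in the spirit of Herman \cite{He}. Lemma~\ref{bern} is a known property of Bernoulli shifts, see e.g.\ \cite{KT}. What is new is that this property can replace the tree recursion in both halves of the scheme, together with Lemma~\ref{harnack} and Proposition~\ref{slow}.

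\subsection{Strategy of the paper}

The average of $g(z)$ is the same matrix with every $\gamma_x$ replaced by the complex number $\gamma_0-\ii\lambda$. It describes a periodic array of absorbing scatterers. We proceed as follows.
\begin{enumerate}
\item Section~\ref{pre} collects properties of $g(z)$ that hold on any group.
\item In Section~\ref{criterion} we prove that the spectrum is absolutely continuous wherever the averaged matrix fails to be summable at an exponential rate.
\item In Section~\ref{hyp} we verify this condition on $\hh^d$. If the averaged matrix were summable, the absorbing array would emit no radiation, and this is impossible when the scattering is weak. We then complete the proof of Theorem~\ref{main}.
\item Section~\ref{cay} contains the proof of Theorem~\ref{cayley}.
\end{enumerate}
The required estimates of the free Green's function are proved in Appendix~\ref{app}.

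\subsection{Notation}

$\cc_+$ is the open upper half-plane, $\ln_+:=\max(\ln,0)$, and $\Im M:=\frac1{2\ii}(M-M^*)$. A {\em Herglotz function} is an analytic map $\cc_+\to\cc_+$. The symbols $\EE_y$, $\PP_y$ refer to integration over $\gamma_y$ alone, and $\avg$ is the average over the indicated set. The neutral element of $\Gamma$ is denoted $o$.

\section{Random Krein matrices on a group}\label{pre}

In this section and the next, $\Gamma$ is any infinite finitely generated group. The function $|x|$ is the word length, or a function comparable with it up to constant factors. We fix $D$ such that $\#\{|x|\le r\}\le\e^{Dr}$ for $r\ge1$.

Let $M(z)$, $z\in\cc_+$, be an analytic family of bounded operators on $\ell^2(\Gamma)$ satisfying
\begin{equation}\label{hypM}
M_{xy}=M_{yx}=M_{ux,uy}\quad(u,x,y\in\Gamma),\qquad \Im M(z)\ge c(z)>0.
\end{equation}
Let $\gamma_x$ be independent with the law \eqref{cauchy}, and set
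\[
g:=(\gamma-M)^{-1},\qquad \hat\gamma:=\gamma_0-\ii\lambda,\qquad\hat g:=(\hat\gamma-M)^{-1}.
\]
The matrix $g$ is symmetric and $\|g\|\le1/c(z)$. This remains true for complex $\gamma_x$ with $\Im\gamma_x\le0$. Besides, $\|\hat g\|\le1/\lambda$.

\subsection{Dependence on one coupling}

Fix $z$ and introduce the Hilbert norm $\|v\|_*^2:=(v|\Im M\,v)$. Since $\Im g=g^*(\Im M)g$, we have
\[
w_x:=\sqrt{\Im g_{xx}}=\|g\delta_x\|_*>0.
\]
Let $x\ne y$. By the formula for a rank one perturbation, the quantities
\[
S_y:=\gamma_y-\frac1{g_{yy}},\qquad\phi:=\frac{g\delta_y}{g_{yy}},\qquad\tau:=\frac{g_{xy}}{g_{yy}},\qquad\chi:=g\delta_x-\tau g\delta_y
\]
do not depend on $\gamma_y$. They satisfy
\begin{equation}\label{rank}
g_{yy}=\frac1{\gamma_y-S_y},\qquad g\delta_x=\chi+\frac{\tau\phi}{\gamma_y-S_y},\qquad\Im S_y=\|\phi\|_*^2 .
\end{equation}

\subsection{Averages}

The law \eqref{cauchy} is the harmonic measure of the lower half-plane seen from $\hat\gamma$. Thus, if $f$ is bounded and analytic there, and continuous up to $\rr$, then
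\begin{equation}\label{jensen}
\EE_yf(\gamma_y)=f(\hat\gamma),\qquad\EE_y\ln|f(\gamma_y)|\ge\ln|f(\hat\gamma)|,\qquad \EE_y|f(\gamma_y)|^p\ge|f(\hat\gamma)|^p\quad(p>0).
\end{equation}
If in addition $\Im f>0$ and $0<p<1$, we can apply the first identity to $(-\ii f)^p$ and take the real part. This gives Kolmogorov's inequality
\begin{equation}\label{kolm}
\EE_y|f(\gamma_y)|^p\le\frac{|f(\hat\gamma)|^p}{\cos(\pi p/2)}.
\end{equation}

\begin{lemma}\label{averages}
We have $\EE g=\hat g$, and $\EE|\lambda g_{xx}|^p\le1/\cos(\pi p/2)$ for $0<p<1$. With a universal constant $C$, for all $x,y$,
\begin{equation}\label{logs}
\EE|\lambda g_{xy}|^{1/2}\le C,\qquad\EE\ln_+\frac1{\lambda|g_{xy}|}\le C+\ln\frac1{\lambda|\hat g_{xy}|}.
\end{equation}
\end{lemma}

\begin{proof}
For a finite $\Lambda\subset\Gamma$, let $g^\Lambda$ be $g$ with $\gamma_u$ replaced by $\hat\gamma$ for $u\in\Lambda$. If $v$ is supported in $\Lambda$, then $g^\Lambda(\hat\gamma-M)v=v$. The vectors $(\hat\gamma-M)v$ with $v$ finitely supported are dense. Hence $g^\Lambda\delta_y\to\hat g\delta_y$ as $\Lambda\nearrow\Gamma$, uniformly in the remaining couplings.

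We apply the mean value identity and the logarithmic inequality in \eqref{jensen} successively to the variables in $\Lambda$, and let $\Lambda\nearrow\Gamma$. We obtain $\EE g=\hat g$ and $\EE\ln|g_{xy}|\ge\ln|\hat g_{xy}|$. In the same way $\EE\big(-\ii(v|gv)\big)^p=\big(-\ii(v|\hat gv)\big)^p$, so that
\[
\EE|(v|gv)|^p\le\frac{(\|v\|^2/\lambda)^p}{\cos(\pi p/2)}.
\]
The choices $v=\delta_x$ and $v=\delta_x\pm\delta_y$ give the two moment bounds. In particular $\EE\ln_+|\lambda g_{xy}|\le C$. Together with the lower bound on $\EE\ln|g_{xy}|$, this proves the last inequality.
\end{proof}

\subsection{Covariant random variables}

For a function $f$ of the couplings define its translates by $f_y(\gamma):=f\big((\gamma_{yx})_{x\in\Gamma}\big)$. For instance, $w_y$ and $g_{yy}$ are the translates of $w_o$ and $g_{oo}$. For a finite nonempty $Y\subset\Gamma$ let
\[
\rho(Y):=\Big\|\frac1{|Y|}\sum_{y\in Y}L(y)\Big\|.
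\]

\begin{lemma}\label{bern}
If $\EE f=0$, then $\EE\big|\frac1{|Y|}\sum_{y\in Y}f_y\big|^2\le\rho(Y)^2\,\EE|f|^2$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $e_0=1,e_1,\dots$ for functions of one coupling. The products $\prod_xe_{\alpha_x}(\gamma_x)$, with $\alpha\ne0$ finitely supported, form an orthonormal basis for the functions of mean zero. The group permutes this basis with finite stabilizers. So the representation $f\mapsto f_y$ is a direct sum of representations $\ell^2(\Gamma/K)$ with $K$ finite, and each of these is contained in $L$.
\end{proof}

\subsection{Spectral types}

Let $\mu_x$ be the measure on $\rr$ representing the Herglotz function $g_{xx}$. The following is the Simon--Wolff argument \cite{SW}.

\begin{lemma}\label{types}
Let $J\subset\rr$ be a deterministic Borel set.
\begin{enumerate}
\item Suppose that for a.e.\ $E\in J$ almost surely $\Im g_{oo}(E+\ii0)>0$. Then almost surely every $\mu_x$ is equivalent on $J$ to the Lebesgue measure.
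\item Suppose that for a.e.\ $E\in J$ almost surely $\sup_{0<\eta\le1}\eta^{-1}\Im g_{oo}(E+\ii\eta)<\infty$. Then almost surely every $\mu_x$ is pure point on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By covariance the hypotheses hold at every site. We have $\EE_x\Im g_{xx}=\Im(\hat\gamma-S_x)^{-1}\le1/\lambda$, so $\EE_x\mu_x$ has a bounded density. Therefore a Lebesgue null set defined in terms of the function $S_x$ is almost surely $\mu_x$-null. The singular part of $\mu_x$ is carried by the set where $\Im g_{xx}(E+\ii0)=\infty$, and there $S_x(E+\ii0)=\gamma_x$.

In case 1, $S_x(E+\ii0)$ is non-real for a.e.\ $E\in J$, hence for $\mu_x$-a.e.\ $E\in J$. So there is no singular part, while the density of $\mu_x$ is positive a.e.

In case 2 the density vanishes. Since $g_{xx}(E+\ii0)\ne0$ a.e., the number $K:=\sup_{0<\eta\le1}\eta^{-1}\Im S_x(E+\ii\eta)$ is finite for a.e., hence for $\mu_x$-a.e., $E\in J$. The Schwarz--Pick inequality gives $|S_x'(E+\ii\eta)|\le K$. If also $S_x(E+\ii0)=\gamma_x$, then $\eta|g_{xx}(E+\ii\eta)|\ge1/K$, so $E$ is an atom of $\mu_x$.
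\end{proof}

\section{A criterion for extended states}\label{criterion}

\subsection{The growth exponent}

The functions $\hat g_{oy}$ are bounded and analytic in $\cc_+$, so they have boundary values $\hat g_{oy}(E)$ for a.e.\ $E\in\rr$. For $z\in\cc_+$, and for a.e.\ real $z$, we define
\begin{equation}\label{theta}
\theta(z):=\limsup_{r\to\infty}\frac1r\ln\sum_{|y|\le r}|\hat g_{oy}(z)| .
\end{equation}
Since $\hat g_{oo}$ has no zeros in $\cc_+$ and is nonzero a.e.\ on $\rr$, we have $0\le\theta\le D$.

\begin{theorem}\label{crit}
Assume \eqref{hypM}, and let $\Gamma$ have the rapid decay property. Then for almost every $E$ with $\theta(E)>0$ we have $\Im g_{oo}(E+\ii0)>0$ almost surely.
\end{theorem}

The hypothesis can be checked at non-real energies:

\begin{lemma}\label{boundary}
Let $J_+:=\{E\in\rr\mid\theta(E)>0\}$. If $\theta(z)>0$ for some $z\in\cc_+$, then $J_+$ has positive measure. Moreover, almost every $E$ with $\limsup_{\eta\searrow0}\theta(E+\ii\eta)>0$ belongs to $J_+$.
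\end{lemma}

\begin{proof}
The function $\ln\sum_{|y|\le r}|\hat g_{oy}(z)|$ is the logarithm of the norm of a bounded analytic vector function. It is therefore dominated by the Poisson integral of its boundary values. It is also at most $Dr-\ln\lambda$. By Fatou's lemma $\theta(z)\le D\,\omega_z(J_+)$, where $\omega_z$ is the harmonic measure. Finally, $\omega_{E+\ii\eta}(J_+)\to0$ for a.e.\ $E\notin J_+$.
\end{proof}

\subsection{Comparison of two sites}

\begin{lemma}\label{harnack}
There is a universal $C$ such that for $x\ne y$ and $z\in\cc_+$
\[
\EE\ln_+\frac{w_y}{w_x}\le C+\ln\frac1{\lambda|\hat g_{xy}|}.
\]
\end{lemma}

\begin{proof}
We may assume $\hat g_{xy}\ne0$. Then $\tau\neq0$ almost surely, by \eqref{logs}. Put $\zeta:=\gamma_y-S_y$. Project the second identity of \eqref{rank} onto $\phi$, orthogonally with respect to $\|\cdot\|_*$. This gives $w_x\ge|\tau|\,\|\phi\|_*\,|b+\zeta^{-1}|$, where $b\in\cc$ does not depend on $\gamma_y$. On the other hand, $|g_{xy}|w_y=|\tau|\,\|\phi\|_*|\zeta|^{-2}$. Hence
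\begin{equation}\label{ratio}
\frac{w_x}{\lambda|g_{xy}|w_y}\ge\frac{|\zeta|\,|1+b\zeta|}{\lambda}.
\end{equation}
Write $\gamma_y=\gamma_0+\lambda\tan\vartheta$ and $e:=(\sin\vartheta,\cos\vartheta)$. Then $|\zeta|\ge|v_1\cdot e|$ and $|1+b\zeta|\ge|v_2\cdot e|$, where
\[
v_1:=(\lambda,\gamma_0-S_y),\qquad v_2:=bv_1+(0,1).
\]
The determinant of these two vectors is $\lambda$, so $|v_1||v_2|\ge\lambda$.

For any $v\in\cc^2\setminus\{0\}$, either $\Re v$ or $\Im v$ has length at least $|v|/\sqrt2$. Since $\vartheta$ is uniform, $\PP_y\big(|v\cdot e|\le\epsilon|v|\big)\le\sqrt2\,\epsilon$. Consequently the right-hand side of \eqref{ratio} is less than $\epsilon^2$ with probability at most $2\sqrt2\,\epsilon$. Thus
\[
\EE\ln_+\frac{\lambda|g_{xy}|w_y}{w_x}\le C,
\]
and it remains to add the second inequality of \eqref{logs}.
\end{proof}

\subsection{Proof of Theorem~\ref{crit}}

Fix $E$ with $\theta:=\theta(E)>0$. Discarding a null set of energies, we assume that $\hat g_{oo}(E)\ne0$ and that $g_{oo}(E+\ii0)$ exists and is finite almost surely. Constants below may depend on $E$ and on the model.

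\paragraph{Step 1: choice of sites.}
Set $\kappa:=\theta/(8D)$. We claim that there are arbitrarily small $t>0$ and finite nonempty sets $Y\subset\Gamma\setminus\{o\}$ such that
\begin{equation}\label{adm}
|\hat g_{oy}(E)|>t\quad\text{for }y\in Y,\qquad\qquad\rho(Y)^2\le t^{1+2\kappa}.
\end{equation}

Take a large $r$ with $\sum_{|y|\le r}|\hat g_{oy}(E)|\ge\e^{\theta r/2}$. The terms not exceeding $\e^{-Dr}$ contribute at most $1$. The others fall into $O(r)$ dyadic ranges. So for some $t\ge\e^{-Dr}$ the set
\[
Y:=\{|y|\le r\mid t<|\hat g_{oy}(E)|\le2t\}
\]
satisfies $t|Y|\ge\e^{\theta r/3}$. Since $\sum_y|\hat g_{oy}(E)|^2\le\lambda^{-2}$, we also have $t^2|Y|\le\lambda^{-2}$. Hence $t\to0$ as $r\to\infty$, and $o\notin Y$ for large $r$. By \eqref{RD},
\[
\rho(Y)^2\le\frac{C(1+r)^{2N}}{|Y|}\le t\,\e^{-\theta r/4}\le t^{1+2\kappa}
\]
for large $r$. This proves the claim.

\paragraph{Step 2: tightness.}
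From now on $z=E+\ii\eta$. Let $m=m(\eta)>0$ be a median of $w_o$. We show that
\begin{equation}\label{tight}
\EE\Big|\ln\frac{w_o}{m}\Big|\le C\qquad\text{for all sufficiently small }\eta.
\end{equation}

By Step 1 we can fix a finite $Y_0\not\ni o$ with $\rho(Y_0)\le\frac12$, on which $|\hat g_{oy}(z)|$ is bounded away from zero for small $\eta$. Let $p(u):=\PP(w_o>u)$. Lemma~\ref{bern}, applied to $1_{\{w_o>u\}}-p(u)$, gives
\[
\frac1{|Y_0|}\sum_{y\in Y_0}\PP(w_o>u\ge w_y)\ge\big(1-\rho(Y_0)\big)\,p(u)\big(1-p(u)\big)\ge\frac14\min\big(p(u),1-p(u)\big).
\]
Integrate with respect to $\dd u/u$. The right-hand side yields $\frac14\EE|\ln(w_o/m)|$. The left-hand side yields the average of $\EE\ln_+(w_o/w_y)$ over $Y_0$, which is bounded by Lemma~\ref{harnack}. This proves \eqref{tight}.

If $\liminf_{\eta\searrow0}m(\eta)>0$, then \eqref{tight} implies that the limit of $w_o$ is almost surely positive, and the theorem follows. So assume that $m(\eta)\to0$ along a sequence. We will derive a contradiction.

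\paragraph{Step 3: good sites.}
Take $t$ and $Y$ as in \eqref{adm}, with $t$ small. Then take $\eta$ from the above sequence, small depending on $t$ and $Y$. In particular $|\hat g_{oy}(z)|\ge t$ on $Y$. By \eqref{logs} and Markov's inequality, for $y\in Y$,
\[
\PP\big(|g_{oy}|\le t^{1+\kappa}\big)\le\frac{C+\ln\frac1{\lambda t}}{\ln\frac1{\lambda t^{1+\kappa}}}.
\]
The right-hand side tends to $\frac1{1+\kappa}$ as $t\to0$. Hence $\PP(|g_{oy}|>t^{1+\kappa})\ge2c_0$ for small $t$, where $c_0:=\frac\kappa{4(1+\kappa)}$.

By \eqref{logs} and \eqref{tight}, the random variables
\[
|\gamma_y|,\qquad|g_{yy}|^{\pm1},\qquad|g_{oy}|,\qquad w_o/m,\qquad(w_y/m)^{\pm1}
\]
are bounded in probability, uniformly in $y$ and in small $\eta$. Use the notation of \eqref{rank} with $x=o$. It follows that for some $K$, independent of $t$, $Y$ and $\eta$, the event
\[
\mathcal A_y:=\Big\{|S_y|\le K,\quad|\tau|\ge\frac{t^{1+\kappa}}K,\quad\frac mK\le\|\phi\|_*\le Km,\quad\|\chi\|_*\le Km\Big\}
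\]
has probability at least $c_0$ for each $y\in Y$. This event does not depend on $\gamma_y$.

\paragraph{Step 4: resonances.}
Put $\delta:=t^{1+2\kappa}$ and
\[
\mathcal R_y:=\{|g_{yy}|\ge1/\delta\}=\{|\gamma_y-S_y|\le\delta\}.
\]
These events are translates of $\mathcal R_o$, and $\PP(\mathcal R_o)\le2\delta/(\pi\lambda)$.

On $\mathcal A_y$ we have $\Im S_y\le K^2m^2$, which is at most $\delta/2$ once $\eta$ is small enough. This is where the assumption $m\to0$ is used. The density \eqref{cauchy} is bounded below on $[-K-1,K+1]$. Integrating over $\gamma_y$, we get
\begin{equation}\label{first}
\PP(\mathcal A_y\cap\mathcal R_y)\ge c_1\delta,\qquad y\in Y,
\end{equation}
with $c_1>0$ independent of $t$. By \eqref{rank}, the event $\mathcal A_y\cap\mathcal R_y$ is contained in
\[
\mathcal B:=\big\{w_o\ge m\,(K^{-2}t^{-\kappa}-K)\big\}.
\]
Let $Z:=\frac1{|Y|}\sum_{y\in Y}1_{\mathcal R_y}$. Lemma~\ref{bern} and the inequality $\rho(Y)^2\le\delta$ give
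\[
\EE Z^2\le\PP(\mathcal R_o)^2+\rho(Y)^2\,\PP(\mathcal R_o)\le C\delta^2.
\]
Combining this with \eqref{first}, we obtain
\[
c_1\delta\le\EE(Z1_{\mathcal B})\le\big(C\delta^2\,\PP(\mathcal B)\big)^{1/2}.
\]
So $\PP(\mathcal B)$ is bounded below independently of $t$. But \eqref{tight} implies $\PP(\mathcal B)\le C/\ln(K^{-2}t^{-\kappa}-K)$. For small $t$ this is a contradiction. \qed

\section{Green's operators on hyperbolic space}\label{hyp}

We return to the setting of Theorem~\ref{main}. We take $|x|:=\dist(o,x)$, which is comparable with the word length by the \v Svarc--Milnor lemma. Distinct points of $\Gamma$ are at distance at least some $r_0>0$, and every point of $\hh^d$ is within a bounded distance from $\Gamma$.

\subsection{The Hamiltonian}\label{ham}

Let $\mathrm{ev}:\operatorname{Dom}H_0\to\ell^2(\Gamma)$ be the restriction to $\Gamma$. It is bounded in the graph norm, by elliptic regularity and the Sobolev embedding on disjoint balls. It is surjective, as one sees using bump functions, and its kernel is dense in $L^2$. Hence for $z\notin[0,\infty[$ the operator
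\[
\cG(z):=\big(\mathrm{ev}\,(H_0-\bar z)^{-1}\big)^*,\qquad\cG(z)q=\sum_xq_xG(z;\cdot,x),
\]
is bounded and bounded below.

The number $-\Sigma(z)$ is the regular part of $G(z;x,y)$ on the diagonal, up to a constant. The resolvent identity therefore gives for the matrix \eqref{defM}
\begin{equation}\label{weyl}
M(z)-M(z')=(z-z')\,\cG(\bar z')^*\cG(z).
\end{equation}
For $\beta>n/2$ the rows of $M(-\beta^2)$ are summable, by \eqref{Gas} below. So $M(z)$ is bounded for all $z\notin[0,\infty[$. We also have $M(z)^*=M(\bar z)$ and $\Im M(z)=\Im z\,\cG(z)^*\cG(z)$. Thus \eqref{hypM} holds.

We use Krein's formula in the form of \cite[Theorem 2.1]{Po}. It states that, under the above properties of $\mathrm{ev}$ and $M$, for every self-adjoint operator $\gamma$ on $\ell^2(\Gamma)$ there is a self-adjoint $H^\gamma$ with
\[
(H^\gamma-z)^{-1}=(H_0-z)^{-1}+\cG(z)g(z)\cG(\bar z)^*,\qquad z\notin\rr.
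\]
This is the precise meaning of \eqref{krein}.

\begin{lemma}\label{cyclic}
There are vectors $\psi_x$, $x\in\Gamma$, whose spectral measures for $H^\gamma$ are $(1+t^2)^{-1}\dd\mu_x(t)$. On the orthogonal complement of the reducing subspace they generate, $H^\gamma$ coincides with $H_0$.
\end{lemma}

\begin{proof}
Let $\Phi(z):=\cG(z)g(z)$. Krein's formula and \eqref{weyl} give
\[
\Phi(z)=\big(1+(z-\ii)(H^\gamma-z)^{-1}\big)\Phi(\ii).
\]
With $\psi_x:=\Phi(\ii)\delta_x$ we obtain
\begin{equation}\label{ward}
\Im g_{xx}(z)=\Im z\,\|\Phi(z)\delta_x\|^2=\Im z\,\Big\|\frac{H^\gamma-\ii}{H^\gamma-z}\psi_x\Big\|^2 ,
\end{equation}
which identifies the spectral measures. The subspace generated by the $\psi_x$ contains the range of $\Phi(z)$ for all non-real $z$. Since $g(z)$ has dense range, it contains the range of $\cG(z)$. So $\cG(\bar z)^*$ vanishes on its complement, and there the two resolvents agree.
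\end{proof}

\subsection{The averaged Green's function}

We use the half-space model, with points $x=(u_x,v_x)\in\rr^n\times\,]0,\infty[$ and $o=(0,1)$. Set
\[
P(x,\xi):=\frac{v_x}{|u_x-\xi|^2+v_x^2},\qquad \sigma:=\frac n2+\beta,\qquad a:=\Re\sigma,\qquad k:=1+|\beta|.
\]
Fix $0<\epsilon<n/4$ and assume that
\begin{equation}\label{strip}
0<\Re\beta\le\frac n2-2\epsilon,\qquad\text{so that}\qquad\frac n2<a\le n-2\epsilon .
\end{equation}

The rows of $T$ are not summable in this range. We isolate the part responsible for this. Let $B_y\subset\rr^n$ be the ball with center $u_y$ and radius $k^{-1/2}v_y$. With the constant $c(\beta)\ne0$ from \eqref{Gform}, define
\[
V_{yx}:=c(\beta)\,v_y^\sigma\avg_{\xi\in B_y}P(x,\xi)^\sigma,\qquad U:=T-V.
\]
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{kernel}
Under \eqref{strip}, with $C$ depending only on $\Gamma$, $o$ and $\epsilon$,
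\begin{align}
\sum_{y\in\Gamma}|U_{yx}|\,\e^{\epsilon\dist(x,y)}&\le Ck^{\,n-1-\epsilon/4},&&x\in\Gamma,\label{Ubound}\\
v_y^a\avg_{|\xi-u_y|\le v_y}P(x,\xi)^a&\le C\e^{-\epsilon\dist(x,y)},&&x,y\in\hh^d.\label{Pbound}
\end{align}
\end{lemma}

\begin{proposition}\label{slow}
There is $C_\epsilon$ with the following property. If $z=-\beta^2\in\cc_+$ satisfies \eqref{strip} and
\begin{equation}\label{weak}
\lambda+|\Im\Sigma(z)|\ge C_\epsilon\,k^{\,n-1-\epsilon/4},
\end{equation}
then $\theta(z)\ge\epsilon$.
\end{proposition}

\begin{proof}
Suppose that $\theta(z)<\epsilon$. Then $q:=\hat g(z)\delta_o$ belongs to the space $\ell^1_\epsilon$ with the norm $\|q\|_\epsilon:=\sum_x|q_x|\e^{-\epsilon|x|}$. It solves
\begin{equation}\label{eqq}
\alpha q-Tq=\delta_o,\qquad\alpha:=\hat\gamma+\Sigma(z).
\end{equation}
Since $\Im\Sigma(z)<0$, we have $|\alpha|\ge\lambda+|\Im\Sigma(z)|$. By \eqref{Ubound}, $U$ is bounded on $\ell^1_\epsilon$, with $\|U\|\le Ck^{n-1-\epsilon/4}$.

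Define the {\em far field}
\[
F(\xi):=\sum_xq_xP(x,\xi)^\sigma .
\]
By \eqref{Pbound} with $y=(0,R)$, the series converges absolutely in $L^1(\{|\xi|\le R\})$ for every $R$. Thus
\[
(Vq)_y=c(\beta)\,v_y^\sigma\avg_{B_y}F,
\]
and \eqref{eqq} shows that $Vq=\alpha q-Uq-\delta_o$ belongs to $\ell^1_\epsilon$.

We claim that $F=0$ almost everywhere. For $\xi\in\rr^n$ let $y_j(\xi)$ be a point of $\Gamma$ nearest to $(\xi,2^{-j})$, chosen measurably. Its height is comparable with $2^{-j}$, and its horizontal distance from $\xi$ is $O(2^{-j})$. Hence the average of $F$ over $B_{y_j(\xi)}$ tends to $F(\xi)$ at every Lebesgue point. Each $y\in\Gamma$ equals $y_j(\xi)$ on a set of measure $O(2^{-jn})$, and $|y_j(\xi)|\le j\ln2+C_R$ for $|\xi|\le R$. Therefore, with a constant independent of $j$,
\[
\int_{|\xi|\le R}\Big|\avg_{B_{y_j(\xi)}}F\Big|\,\dd\xi\le C\,2^{-j(n-a-\epsilon)}\|Vq\|_\epsilon .
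\]
This tends to zero, because $n-a-\epsilon\ge\epsilon$. The claim follows from Fatou's lemma.

Consequently $Vq=0$, and \eqref{eqq} becomes $\alpha q=\delta_o+Uq$. If $|\alpha|\ge2\|U\|$, this gives $\|q\|_\epsilon\le2/|\alpha|$. The identity $\alpha F=0$ now reads
\[
P(o,\xi)^\sigma=-\sum_x(Uq)_xP(x,\xi)^\sigma .
\]
We average its absolute value over $|\xi|\le1$ and use \eqref{Pbound} with $y=o$:
\[
2^{-n}\le C\|Uq\|_\epsilon\le\frac{2C\|U\|}{|\alpha|}.
\]
This contradicts \eqref{weak} if $C_\epsilon$ is large enough.
\end{proof}

\subsection{Absolutely continuous spectrum}

Let us examine \eqref{weak} in the strip \eqref{strip}. For $d=2$ it follows from $\lambda\ge C_\epsilon k^{-\epsilon/4}$. For $d=3$ it reads
\[
\lambda+\frac{|\Im\beta|}{4\pi}\ge C_\epsilon k^{1-\epsilon/4},\qquad\text{where } k\le2+|\Im\beta|.
\]
In both dimensions we draw two conclusions. For every $\lambda>0$, \eqref{weak} holds when $|\beta|$ is large. For $\lambda$ larger than some $\lambda_\epsilon$, it holds in the whole strip.

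If $E>-(\frac n2-2\epsilon)^2$, then $z=E+\ii\eta$ satisfies \eqref{strip} for small $\eta$. By Proposition~\ref{slow} and Lemma~\ref{boundary}, $\theta(E)>0$ for almost every $E$ in a half-line $]E_+(\lambda),\infty[$. For $\lambda\ge\lambda_\epsilon$ we may take $E_+(\lambda)\le-(\frac n2-2\epsilon)^2$.

Theorem~\ref{crit} and part 1 of Lemma~\ref{types} show that almost surely all $\mu_x$ are equivalent to the Lebesgue measure on this half-line. Since $H_0$ is purely absolutely continuous, Lemma~\ref{cyclic} yields part 2 of Theorem~\ref{main}. As $\epsilon$ is arbitrary, we can choose $E_+(\lambda)\to-\frac{n^2}4$.

\subsection{Point spectrum}

Fix $\delta>0$ and choose $p<1$ with $p(n+\delta)>n$. Let $E=-b^2$ with $b\ge\frac n2+\delta$, and let $z=E+\ii\eta$. Then $\Re\beta\ge b$. By \eqref{Gas},
\[
\sum_x|T_{yx}(z)|^p\le C\sum_{x\ne o}\e^{-p(\frac n2+b)|x|}=:Q(b).
\]
The sum converges because $\#\{|x|\le r\}\le C\e^{nr}$, and $Q(b)$ decreases to $0$ as $b\to\infty$. Put $\varkappa:=\lambda^{-p}/\cos(\pi p/2)$ and $f(y):=\EE|g_{yo}|^p$.

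For $y\ne o$ we have $g_{yo}=\tau/(\gamma_y-S_y)$. Therefore \eqref{jensen} and \eqref{kolm} give
\[
\EE_y\big|(\gamma_y+\Sigma)g_{yo}\big|^p\ge\frac{|\tau|^p\,|\hat\gamma+\Sigma|^p}{|\hat\gamma-S_y|^p}\ge\varkappa^{-1}\,\EE_y|g_{yo}|^p .
\]
Besides, $(\gamma_y+\Sigma)g_{yo}=\sum_xT_{yx}g_{xo}$ for $y\ne o$, and $f(o)\le\varkappa$ by Lemma~\ref{averages}. Hence
\[
f(y)\le\varkappa\Big(\delta_{oy}+\sum_x|T_{yx}|^pf(x)\Big).
\]
The function $f$ is bounded. If $\varkappa Q(b)<1$, iteration gives $\sum_yf(y)\le\varkappa/(1-\varkappa Q(b))$.

Since $E<0$, the norm of $\cG(z)$ is bounded for $0<\eta\le1$. By \eqref{ward},
\[
\EE\big(\eta^{-1}\Im g_{oo}(z)\big)^{p/2}\le C\,\EE\|g\delta_o\|^p\le C\sum_yf(y)\le C'.
\]
The quantity $\eta^{-1}\Im g_{oo}(E+\ii\eta)$ increases as $\eta$ decreases, so its supremum is almost surely finite. Part 2 of Lemma~\ref{types} and Lemma~\ref{cyclic} now give pure point spectrum wherever $\varkappa Q(b)<1$.

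For every $\lambda$ this condition holds for large $b$. For large $\lambda$ it holds for all $b\ge\frac n2+\delta$. This proves part 3 of Theorem~\ref{main}, with $E_-(\lambda)\to-\frac{n^2}4$.

\subsection{The spectrum as a set}

By Lemma~\ref{averages}, the measure $\EE\mu_o$ has the density $\frac1\pi\Im\hat g_{oo}(E)$. This is at least $\frac\lambda\pi|\hat g_{oo}(E)|^2$, which is positive almost everywhere. So for an open interval $J$, the event that $\mu_x(J)>0$ for some $x$ has positive probability. This event is invariant under $\Gamma$, hence it has probability one. Taking all intervals with rational endpoints, we obtain part 1. The proof of Theorem~\ref{main} is complete. \qed

\section{Green's operators on Cayley graphs}\label{cay}

We now prove Theorem~\ref{cayley}. Take $M(z):=z-A$, which satisfies \eqref{hypM}. Then $g(z)$ is the resolvent of $A+\gamma$, and $\mu_x$ is the spectral measure of $\delta_x$.

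For $\zeta$ outside the spectrum of $A$, let $\theta_0(\zeta)$ be the exponent \eqref{theta} formed from the matrix $(A-\zeta)^{-1}$. Then
\[
\theta(z)=\theta_0(z-\gamma_0+\ii\lambda).
\]
Let $\nu$ be the degree of the graph. By Kesten's theorem \cite{Ke}, non-amenability means that $\|A\|<\nu$. Pick $E_0\in\,]\|A\|,\nu[$. The matrix $A^j$ has nonnegative entries and row sums $\nu^j$, and $(A^j)_{oy}=0$ for $|y|>j$. Hence
\[
\sum_{|y|\le r}\big|(A-E_0)^{-1}_{oy}\big|\ge\frac{\nu^r}{E_0^{r+1}},\qquad r\in\mathbb N,
\]
so $\theta_0(E_0)>0$.

Consider a small closed disc around $E_0$, disjoint from the spectrum of $A$. By subharmonicity and Fatou's lemma, as in Lemma~\ref{boundary}, $\theta_0(E_0)$ is at most the mean of $\theta_0$ over the boundary circle. Since $\theta_0(\bar\zeta)=\theta_0(\zeta)$, there is $\zeta_0\in\cc_+$ with $\theta_0(\zeta_0)>0$.

Set $\lambda_0:=\Im\zeta_0$. For $\lambda<\lambda_0$ the function $\theta$ is positive at the point $\zeta_0+\gamma_0-\ii\lambda\in\cc_+$. By Lemma~\ref{boundary} the set $J_+$ has positive measure. By Theorem~\ref{crit} and Lemma~\ref{types}, almost surely all $\mu_x$ are equivalent on $J_+$ to the Lebesgue measure. \qed

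\appendix

\section{Estimates of the free Green's function}\label{app}

With $r=\dist(x,y)$, the Green's function of \cite[Sect.~3.1]{DGR} equals $\frac{\e^{-\beta r}}{4\pi\sinh r}$ for $d=3$. For $d=2$ it is the Legendre function $\frac1{2\pi}Q_{\beta-1/2}(\cosh r)$. In both cases
\begin{equation}\label{Gform}
G(-\beta^2;x,y)=c(\beta)\,\e^{-\sigma r}\,{}_2F_1\Big(\frac n2,\sigma;1+\beta;\e^{-2r}\Big),\qquad c(\beta):=\frac{\Gamma(\sigma)}{2\pi^{n/2}\Gamma(1+\beta)},
\end{equation}
where $\Gamma(\cdot)$ is Euler's function. For $n\le2$ and $\Re\beta\ge0$ all coefficients of the hypergeometric series have modulus at most $1$. Using also Stirling's formula, we get, uniformly in $\Re\beta\ge0$ and $r\ge\min(r_0,1)$,
\begin{equation}\label{Gas}
G(-\beta^2;x,y)=c(\beta)\,\e^{-\sigma r}\big(1+O(\e^{-2r})\big),\qquad|c(\beta)|\le Ck^{\frac n2-1}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{kernel}]
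All expressions are unchanged by horizontal translations and by dilations. These are isometries, so they carry $\Gamma$ to another $r_0$-separated set. We may therefore assume $x=(0,1)$. Write
\[
y=(u,v),\qquad\langle u\rangle:=(1+|u|^2)^{1/2},\qquad s:=\frac v{\langle u\rangle},\qquad b:=n-\frac\epsilon2 .
\]
Then
\[
\e^r+\e^{-r}=\frac{\langle u\rangle^2}{v}(1+s^2),\qquad V_{yx}=c(\beta)\,v^\sigma\avg_{\xi\in B_y}\langle\xi\rangle^{-2\sigma}.
\]

\emph{The region $s\le\frac14$.} Here $\e^{-r}=v\langle u\rangle^{-2}\big(1+O(s^2)\big)$, where the last factor is real and comparable with $1$. Since $\Re\sigma$ is bounded, \eqref{Gas} gives
\[
T_{yx}=c(\beta)\,v^\sigma\langle u\rangle^{-2\sigma}\Big(1+O\big(\min(1,ks^2)\big)\Big).
\]
The same formula holds for $V_{yx}$. Indeed, on $B_y$ we have $\langle\xi\rangle\asymp\langle u\rangle$, and the second derivatives of $\langle\xi\rangle^{-2\sigma}$ are $O(k^2\langle u\rangle^{-2a-2})$. The linear term of the Taylor expansion averages to zero, and the squared radius of $B_y$ is $v^2/k$.

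As $b\le2$, we have $\min(1,ks^2)\le k^{b/2}s^b$. Therefore
\[
|U_{yx}|\,\e^{\epsilon r}\le C|c(\beta)|\,k^{b/2}\,\langle u\rangle^{-(a-\epsilon)}s^{a-\epsilon+b}.
\]
By a volume comparison, a separated set has $O(2^{jn})$ points with $\langle u\rangle\asymp2^i$ and $s\asymp2^{-j}$. So this region contributes to \eqref{Ubound} at most
\[
C|c(\beta)|\,k^{b/2}\sum_{i,j\ge0}2^{-i(a-\epsilon)}\,2^{-j(a-\frac32\epsilon)}\le C|c(\beta)|\,k^{b/2},
\]
because $a>\frac n2>2\epsilon$. In this region the left-hand side of \eqref{Pbound} is $O(\e^{-ar})$.

\emph{The region $s>\frac14$.} Here $v>\frac14$ and $\e^r\asymp v$. A separated set has $O(1)$ points in this region with $v$ in a given dyadic range. By \eqref{Gas}, $|T_{yx}|\le C|c(\beta)|v^{-a}$.

Since $b<n<2a$, the average of $\langle\xi\rangle^{-2a}$ over any ball of radius $\ell$ is at most the average of $|\xi|^{-b}$, which is $O(\ell^{-b})$. Hence
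\[
|V_{yx}|\le C|c(\beta)|\,k^{b/2}v^{a-b},\qquad a-b\le-\tfrac32\epsilon .
\]
After multiplication by $\e^{\epsilon r}\asymp v^\epsilon$, both bounds are summable over the dyadic ranges. So this region also contributes at most $C|c(\beta)|k^{b/2}$. The same estimate with $\ell=v$ proves \eqref{Pbound} in this region.

Finally, $|c(\beta)|k^{b/2}\le Ck^{n-1-\epsilon/4}$ by \eqref{Gas}. This proves \eqref{Ubound}.
\end{proof}

\end{document}
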